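# Convexity Suffices: The Affine Stein–Tomas Theorem in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Stein–Tomas restriction theorem requires nonvanishing curvature, and its constant depends on the hypersurface. In the plane, Sjölin showed that both defects disappear for convex curves once arclength is replaced by affine arclength. Whether the same holds for convex hypersurfaces is a question going back to Carbery and Ziesler (2002).

We answer it affirmatively in every dimension. The endpoint Stein–Tomas inequality holds for the affine surface measure of every convex hypersurface, with a constant depending only on the dimension. No smoothness, finite type or multiplicity assumption is needed. In fact, we obtain uniform scale-invariant estimates slightly beyond the Stein–Tomas exponent.

The main tool is a decoupling inequality for Macbeath regions whose loss depends on the shapes of the regions but not on their positions.

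## 1 Introduction

The Stein–Tomas theorem [To, St] states that the Fourier transform maps $L^{2(d+1)/(d+3)}(\mathbb R^d)$ to $L^2(S)$ when $S$ is a smooth compact hypersurface whose Gaussian curvature $\kappa_S$ does not vanish. When the curvature degenerates, the natural substitute for surface measure $\sigma$ is the *affine surface measure*
$$d\mu=\kappa_S^{1/(d+1)}\,d\sigma .$$
With this measure the inequality is affinely invariant, so one may hope for a single constant serving a large class of hypersurfaces.

In the plane, convex curves form such a class [Sj, Fr]. In higher dimensions, Carbery and Ziesler [CZ] showed that nonnegative Gaussian curvature is not enough. They also observed that a uniform estimate implies a form of the affine isoperimetric inequality, which holds for all convex bodies. This raised the question of whether convexity is enough; see also [AS, CKZ]. In this paper, we show that it is.

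### 1.1 Restriction to rough convex hypersurfaces

The classical proof uses the Fourier decay of $\mu$, which is not available for a general convex hypersurface. We use decoupling instead, and meet three obstacles.

**No model surface.** The pieces of a convex hypersurface need not resemble a paraboloid after rescaling, so the theorem of Bourgain and Demeter [BD] does not apply to them.

**Too many scales.** If we round off the vertices of a polytope, all of $\mu$ sits near the vertices. Their mutual distances can occupy arbitrarily many scales, and even a logarithmic loss in the diameter is fatal.

**Scale invariance.** The inequality leaves no room for the $\varepsilon$-loss of decoupling. We must find a power gain whenever the function is spread out.

### 1.2 Main contributions

A *convex hypersurface* is the boundary of a closed convex set with nonempty interior. Its curvature exists almost everywhere by Alexandrov's theorem.

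**Theorem 1.1.** *For every $d\ge3$ there is $p_d>\frac{2(d+1)}{d+3}$ with the following property. If $1\le p<p_d$ and $s=\frac{d-1}{d+1}p'$, then*
$$\|\widehat f\|_{L^s(S,\mu)}\le C_{d,p}\|f\|_{L^p(\mathbb R^d)}$$
*for every convex hypersurface $S\subset\mathbb R^d$ and every Schwartz function $f$. In particular, this holds for $p=\frac{2(d+1)}{d+3}$ and $s=2$.*

By duality, we get a Strichartz inequality for every convex dispersion relation.

**Corollary 1.2.** *Let $\varphi$ be a convex function on an open convex set $U\subset\mathbb R^n$, $n\ge2$. Then*
$$\Big\|\int_U e^{2\pi i(y\cdot\xi+t\varphi(\xi))}(\det\nabla^2\varphi)^{\frac1{2n+4}}\,a(\xi)\,d\xi\Big\|_{L^{2(n+2)/n}(\mathbb R^{n+1})}\le C_n\|a\|_2 .$$

Our main tool is the following inequality. Informally, an *$N$-bounded family* consists of functions with spectra in boundedly overlapping Macbeath regions at a common height above a convex graph. Each region has inradius at least $1/N$ and circumradius at most $N$, and the distances between regions are unrestricted. The precise definition is in Section 3.

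**Theorem 1.3.** *Let $1<r\le\frac{d+1}{d-1}$ and $\varepsilon>0$. Every $N$-bounded family $(f_P)$ in $\mathbb R^d$, $d\ge 2$, satisfies*
$$\Big\|\sum_P f_P\Big\|_{2r}^2\lesssim_\varepsilon N^\varepsilon\sum_P\|f_P\|_{2r}^2 .$$

### 1.3 Landscape of affine restriction

The table lists the closest earlier results known to us.

| Class | Dimension | Estimate |
|---|---|---|
| All convex curves [Sj, Fr] | $d=2$ | Full range, uniform |
| Certain surfaces of revolution [AS, CKZ] | $d=3$ | Stein–Tomas endpoint |
| Graphs with multiplicity bounds [Ob] | $d\ge3$ | Weak type at $p=4/3$ |
| Certain polynomial hypersurfaces of revolution [Sto] | $d\ge3$ | Beyond Stein–Tomas, depends on the degree |
| Compact smooth surfaces [Li] | $d=3$ | Stein–Tomas up to $\varepsilon$-losses |
| Convex analytic, finite type [LO] | $d=3,4$ | Endpoint, depends on the surface |
| **All convex hypersurfaces** (Theorem 1.1) | $d\ge3$ | **Beyond Stein–Tomas, uniform** |

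We do not optimize $p_d$, and we do not reach the conjectural range $p<2d/(d+1)$.

### 1.4 Related work

**Decoupling.** Roy [Ro] proved uniform decoupling for planar convex curves. Cushman, Demeter and Wu [CDW1, CDW2] obtained diameter-free estimates in the plane. Our localized inequality (5.1) is a version of refined decoupling [GIOW, CIW], and Section 5 uses the high–low idea of [GMW]. Oliveira and Ramos [OR] use entropy in a different way to decouple the paraboloid in $\mathbb R^3$.

**Projection theorems.** Section 4 exploits an approximate product structure inside thin tubes. This idea comes from Orponen's theorem on the Assouad dimension of projections [Or]; see also [Wu]. Averaging entropy over scales follows Hochman and Shmerkin [HS].

**Removing losses.** Section 6 uses variants of Tao's sparse collections of balls [Ta] and Wolff's two-ends reduction [Wo].

## 2 Technical overview

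**Decoupling over a bounded range of scales.** We induct on the dimension. From a hypothetical example with a power loss, we build a random point of space-time and a random branch of the tree of caps. At most scales, the loss has two consequences:

1. The slopes of the caps do not concentrate near a hyperplane, since otherwise the lower-dimensional theorem would apply.
2. The time coordinate does not concentrate in a short interval, since there is no loss at a single time.

Entropy telescopes in two directions, which makes position, time and slope nearly independent at most pairs of scales. Together with the two consequences, this makes the random point equidistributed in the spatial directions. But a loss in decoupling requires spatial concentration.

**Removing the diameter.** If the frequencies form many widely separated clusters, then the square function of the clusters gains a power of their number. This gain outweighs any loss from the range of scales.

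**The power gain.** Suppose the extension of a spread-out function is large on a set of measure one. We show that much of this set lies in successively shorter time intervals. After boundedly many steps, this contradicts Plancherel's theorem.

## 3 Preliminaries

### 3.1 Notation

Let $d=n+1$ and $r_n=(n+2)/n$. Frequencies are $(\xi,\lambda)\in\mathbb R^n\times\mathbb R$, with vertical vector $\mathbf e=(0,1)$, and physical points are $(y,t)$. The *spectrum* of a function is the support of its Fourier transform. Two symmetric convex bodies are *comparable* ($\approx$) if each lies in a bounded dilate of the other.

We use local constancy and local $L^2$ orthogonality of band-limited functions in their standard forms. We write $H$, $I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy. Recall that
$$\mathbb P(E)\le\frac{\mathrm{KL}(\mathbb P\,\|\,\mathbb Q)+1}{\log(1/\mathbb Q(E))}.\tag{3.1}$$

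### 3.2 Macbeath regions

An *epigraph* is a closed convex set $\mathcal K\subset\mathbb R^d$ with nonempty interior and recession cone $\mathbb R_{\ge0}\mathbf e$. For an interior point $P$, let $\operatorname{ht}(P)$ be its vertical distance to $\partial\mathcal K$, and put
$$\mathcal M_P=(\mathcal K-P)\cap(P-\mathcal K),\qquad T_P=\mathcal M_P^\circ,\qquad V_P=\operatorname{ht}(P)\,\{y:(y,0)\in T_P\}.$$
These are the Macbeath region, its dual tube, and its range of slopes.

Let $\mathcal L_P$ be the compact convex set of affine functions $\ell\ge0$ on $\mathcal K$ with $\ell(P)=1$, and let $\ell_P$ be its centroid. The *slope* of $c(\lambda-u\cdot\xi)+c'$ is $u$, and $u_P$ denotes the slope of $\ell_P$. We use the metric
$$\operatorname{dist}(P,Q)=\sup_{\ell\in\mathcal L_P}|\log\ell(Q)|.$$
Call $\ell\in\mathcal L_P$ *dominant* if $\ell'\le2(d+1)\ell$ on $\mathcal K$ for all $\ell'\in\mathcal L_P$.

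**Lemma 3.1.**

*(a) If $\operatorname{dist}(P,Q)\lesssim1$, then $\operatorname{ht},\mathcal M,T,V$ are comparable at $P$ and $Q$, with $Q-P\in C\mathcal M_P$ and $u_Q-u_P\in CV_P$. The set $P+\frac12\mathcal M_P$ lies in the unit metric ball about $P$.*

*(b) Upward translation does not increase distances. If $Q$ lies vertically above $P$ and $R=\operatorname{ht}(Q)/\operatorname{ht}(P)$, then*
$$\operatorname{dist}(P,Q)\le\log R,\quad T_Q\subset T_P\subset RT_Q,\quad V_P\subset V_Q\subset RV_P,\quad u_P-u_Q\in CV_Q.$$

*(c) With $h=\operatorname{ht}(P)$, we have $T_P\approx\{|t|\le1/h,\ y+tu_P\in V_P/h\}$. The horizontal projection of $\mathcal M_P$ is $\theta_P=hV_P^\circ$. Supporting slopes at the boundary point below $P$ lie in $u_P+CV_P$.*

*(d) The function $\ell_P$ is dominant, and every $u\in u_P+cV_P$ is the slope of a dominant function.*

*Proof.* We have $T_P=\operatorname{conv}\{\pm\nabla\ell:\ell\in\mathcal L_P\}$ and $1/h=\max_\ell\nabla\ell\cdot\mathbf e$. This gives (a) and (b), apart from the assertions on slopes.

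The centroid satisfies $\ell_P+(\ell_P-\ell)/d\in\mathcal L_P$ for all $\ell\in\mathcal L_P$. Hence $\ell\le(d+1)\ell_P$ on $\mathcal K$, and $\nabla\ell_P\cdot\mathbf e\approx1/h$. Thus $c(-u_P,1)/h\in T_P$, which gives the description of $T_P$. It follows that $(-u,1)/h\in CT_P$ implies $u\in u_P+C'V_P$. This proves the remaining assertions of (a)–(c).

Finally, for $x\in T_P$ the function $\ell_P+\langle x,\cdot-P\rangle/(2d+2)$ is at least $\ell_P/2$ on $\mathcal K$. Taking $x$ horizontal gives (d). ∎

### 3.3 Families

A *family* of height $h$ and parameter $A$ consists of a finite collection $\Theta$ of interior points of an epigraph and functions $f_P\in L^{2r}$, $P\in\Theta$, such that:

- all heights lie in $[h/A,Ah]$;
- each unit metric ball contains at most $A$ points of $\Theta$;
- the spectrum of $f_P$ lies within distance $A$ of $P$.

It has *depth* $R\ge2$ if $\Theta+Rh\mathbf e$ has metric diameter at most $A$. It is *$N$-bounded* if $B(0,1/N)\subset\mathcal M_P\subset B(0,N)$ for all $P$. Implicit constants may depend on $d$, $r$ and $A$. By approximation we may take the $f_P$ to be Schwartz.

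**Lemma 3.2.** *A family of depth $R$ has $O(R^{n/2})$ members, and an $N$-bounded family has $O(N^{4n})$ members. In any family the horizontal projections of the spectra have bounded overlap, and for each $t$,*
$$\Big\|\sum_P f_P(\cdot,t)\Big\|_{2r}^2\lesssim|\Theta|^{1/r'}\sum_P\|f_P(\cdot,t)\|_{2r}^2.\tag{3.2}$$

*Proof.* For $P,Q\in\Theta$ with horizontal coordinates $\xi_P,\xi_Q$,
$$\frac{\ell_P(Q)}{\nabla\ell_P\cdot\mathbf e}+\frac{\ell_Q(P)}{\nabla\ell_Q\cdot\mathbf e}=(u_P-u_Q)\cdot(\xi_P-\xi_Q)+O(h).$$
For a family of depth $R$, normalize affinely so that $h=1/R$ and all $\xi_P,u_P$ are bounded. We use Minty's parameter $\xi+u$ [Mi]. If its values at $P$ and $Q$ differ by at most $\sqrt h$, then the right side is at most $Ch$, so $\operatorname{dist}(P,Q)\lesssim1$ by dominance. This gives the first count.

In an $N$-bounded family, $|u_P|\lesssim N^2$ and $V_P\supset B(0,N^{-2})$. If $|u_P-u_Q|\le cN^{-2}$, then $P$ and $Q$ have dominant functions of equal slope. The same identity for these functions gives $\operatorname{dist}(P,Q)\lesssim1$, and hence the second count.

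Bounded overlap follows from Lemma 3.1(b). By Lemma 3.1(a), there are boundedly overlapping bump functions $\chi_P(\xi)$, adapted to translates of $\theta_P$ and equal to $1$ on the projected spectra. Now (3.2) follows by interpolating the map $(g_P)\mapsto\sum\chi_P(D)g_P$ between $L^2$ and $L^\infty$. ∎

**Lemma 3.3.** *Fix $z\in\mathbb R^n\setminus\{0\}$, $s\in\mathbb R$ and $\Lambda,N\ge2$, and put $w_P=\max_{v\in V_P}v\cdot z$. Suppose that $|u_P\cdot z-s|\le\Lambda w_P$ throughout a family, and that the $w_P$ vary by a factor at most $N$.*

*Then the family splits into $O(\Lambda\log N)$ parts, each of which is sent by a linear projection $\pi$ to a family in $\mathbb R^{d-1}$ of parameter $O(1)$. Depth is preserved, and $\mathcal M_{\pi P}\approx\pi\mathcal M_P$. Each part inherits any decoupling inequality valid for its projection.*

*Proof.* Sort by the dyadic size of $w_P$, and then by the value of $u_P\cdot z$ to precision $cw_P$. By Lemma 3.1(d), each part has a direction $\zeta=(z,s')$ such that each of its points has a dominant function constant along $\zeta$.

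Project along $\zeta$. This does not increase distances. The dominant functions descend to $\pi\mathcal K$, so distances decrease by only $O(1)$, and heights remain comparable. For a dominant $\ell$, the cap $\mathcal K\cap\{\ell\le2\}$ lies in $P+C\mathcal M_P$, which gives $\mathcal M_{\pi P}\approx\pi\mathcal M_P$.

For the last assertion, restrict to hyperplanes orthogonal to $\zeta$ and integrate using Minkowski's inequality. ∎

## 4 Decoupling over a bounded range of scales

In Sections 4 and 5, we fix $1<r\le r_n$ and write $\|\cdot\|=\|\cdot\|_{2r}$.

**Theorem 4.1.** *Every family of depth $R$ satisfies $\|\sum f_P\|^2\lesssim_\varepsilon R^\varepsilon\sum\|f_P\|^2$.*

For $n=0$ a family has $O(1)$ members, and the statement holds for all finite $r$. Let $n\ge1$ and assume the theorem for $n-1$. Let $D(R,A)$ be the best constant, and put
$$\eta=\sup_A\limsup_{R\to\infty}\frac{\log D(R,A)}{\log R}.$$
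Lemma 3.2 gives $\eta\le1$. Suppose that $\eta>0$.

Choose $\varepsilon$ small, and then $A,R,\Lambda,L,J$ large in this order, with $R$ an integer and $\Lambda$ a power of $R$. In this section, $o(1)$ denotes a quantity that tends to $0$ with $\varepsilon$ when the later parameters are large enough. For suitable large $J$, there is a family of height $R^{-J}$ and depth $R^J$ with
$$\Big\|\sum f_P\Big\|^2\ge R^{(\eta-\varepsilon)J}\sum\|f_P\|^2.\tag{4.1}$$

**The tree.** The root, at level $0$, is $\Theta$, with centre any point of $\Theta+\mathbf e$. To form level $j<J$, partition each node of level $j-1$ using a maximal $1$-separated subset of its points $P+R^{-j}\mathbf e$; these net points are the centres. Level $J$ consists of the points $P$ themselves.

A node $\tau$ inherits $T_\tau,V_\tau,u_\tau$ from its centre. Put $f_\tau=\sum_{P\in\tau}f_P$ and $a_\tau=\|f_\tau\|^2$.

Let $\psi_\tau$ be a fixed band-limited Schwartz function rescaled to $RT_\tau$, with $\|\psi_\tau\|=1$ and spectrum in $cR^{-1}T_\tau^\circ$. For $b\in\mathbb R^d$ and children $\sigma$ of $\tau$, put
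$$g_\sigma=f_\sigma\psi_\tau(\cdot-b),\qquad g=\sum_\sigma g_\sigma,\qquad a'_\sigma(b)=\|g_\sigma\|^2,\qquad a_\tau(b)=\|g\|^2 .$$
After a common modulation, both $(f_\sigma)$ and $(g_\sigma)$ are families of depth $R$ and parameter $O(1)$. Their decoupling constants are therefore at most $D/4$, where $D=R^{\eta+\varepsilon}$.

Call $(\tau,b)$ *active* if $a_\tau(b)\ge R^{\eta/2}\sum_\sigma a'_\sigma(b)$. Call a child *narrow* if $V_\sigma\subset R^{-\eta/4}V_\tau$.

**Lemma 4.2.** *Let $(\tau,b)$ be active, with $\tau$ of level $j$. Use horizontal coordinates in which $V_\tau$ is comparable to the unit ball.*

*(a) $\|\sum_{\sigma\text{ narrow}}g_\sigma\|^2\ge a_\tau(b)/4$.*

*(b) For any slab of width $1/R$, the narrow children with no leaf slope $u_P$ in the slab carry at least a fraction $R^{-2}$ of $\sum_\sigma a'_\sigma(b)$.*

*(c) Under the probability density proportional to $|g|^{2r}$, the time coordinate has density $O(R^{-j-\eta/2})$.*

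*Proof.* If $\sigma$ is not narrow, then $w_\sigma\gtrsim R^{-\eta/4}$ for some coordinate vector $z$, while $|u_\sigma-u_\tau|\lesssim1$. By Lemma 3.3 and induction, these children decouple with constant $R^{\eta/4+\varepsilon}$. This gives (a).

Since $V_\sigma\supset B(0,c/R)$, the children with a leaf slope in the slab satisfy the hypothesis of Lemma 3.3 with a bounded factor. They decouple with constant $R^\varepsilon$. Hence the sum of the other narrow children has squared norm at least $\sum_\sigma a'_\sigma(b)$. As $D\le R^2$, this gives (b).

Bernstein's inequality gives $\|g_\sigma(\cdot,t)\|^{2r}\lesssim R^{-j-1}\|g_\sigma\|^{2r}$. By Lemma 3.2 and the inequality $(r-1)n/2\le1$,
$$\|g(\cdot,t)\|^{2r}\lesssim R^{-j}\Big(\sum_\sigma a'_\sigma(b)\Big)^r,$$
which proves (c). ∎

**A Markov chain.** Let $\tau_0$ be the root, and let $X_0$ have density proportional to $|f_{\tau_0}|^{2r}$. Given $(\tau_j,X_j)$, proceed as follows.

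1. Sample $b_j$ with density $|\psi_{\tau_j}(X_j-\cdot)|^{2r}$.
2. Let $\mathcal S$ consist of the narrow children if $(\tau_j,b_j)$ is active, and of all children otherwise. Sample $\tau_{j+1}\in\mathcal S$ with probability proportional to $a'_{\tau_{j+1}}(b_j)$.
3. Sample $X_{j+1}$ with density proportional to $|g_{\tau_{j+1}}|^{2r}$.

Put $D_j=a_{\tau_j}(b_j)/\sum_{\mathcal S}a'_\sigma(b_j)$. Then $D_j\le D$ always, and $D_j<R^{\eta/2}$ at inactive steps. Put $I_j=I(b_j;\tau_{j+1}\mid\tau_j)$. Define three expected relative entropies:

| Quantity | Conditional law | Reference density, up to normalization |
|---|---|---|
| $G_j$ | $X_j$ given $\tau_j$ | $\lvert f_{\tau_j}\rvert^{2r}$ |
| $\alpha_j$ | $X_j$ given $\tau_j,b_j$ | $\lvert g\rvert^{2r}$ |
| $\beta_j$ | $b_j$ given $\tau_{j+1},X_{j+1}$ | $\lvert\psi_{\tau_j}(X_{j+1}-\cdot)\rvert^{2r}$ |

By the chain rule, $G_j-\alpha_j$ is the expected relative entropy of $b_j$ given $\tau_j$, with respect to the density $(a_{\tau_j}(b)/a_{\tau_j})^r$. Similarly, $G_{j+1}+\beta_j$ is that of $b_j$ given $\tau_{j+1}$, with respect to $(a'_{\tau_{j+1}}(b)/a_{\tau_{j+1}})^r$.

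The ratio $a_{\tau_j}(b_j)/a'_{\tau_{j+1}}(b_j)$ equals $D_j$ divided by the probability of choosing $\tau_{j+1}$. Subtracting the two relative entropies therefore gives
$$G_{j+1}-G_j+\alpha_j+\beta_j+(r-1)I_j=r\,\mathbb E\log D_j+rH(\tau_{j+1}\mid\tau_j)+r\,\mathbb E\log\frac{a_{\tau_{j+1}}}{a_{\tau_j}}.$$
Let $S_\tau=\sum_{P\in\tau}\|f_P\|^2$. Jensen's inequality gives $H(\tau_k)+\mathbb E\log S_{\tau_k}\le\log S_{\tau_0}$. Summing over $j<k$ and using (4.1), we get, for every $k\le J$,
$$G_k+\sum_{j<k}\Big(\alpha_j+\beta_j+(r-1)I_j+r\,\mathbb E\log\frac D{D_j}\Big)+r\,\mathbb E\log\frac{D^{J-k}S_{\tau_k}}{a_{\tau_k}}\le2r\varepsilon J\log R.\tag{4.2}$$
Every term on the left is nonnegative.

**Typical scales.** Choose an integer $k$ uniformly in $[J/4,J/2]$, and then $i$ uniformly in $[1,k]$. *Typically* means with probability $1-o(1)$.

By (4.2), the expected proportion of inactive steps is $o(1)$. By the maximal inequality, typically at least half the steps in every interval $[l,i)$ are active. Thus, typically, step $i$ is active and
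$$V_{\tau_i}\subset R^{-\eta(i-l)/10}V_{\tau_l}\qquad(l<i).\tag{4.3}$$
The same holds with $k$ in place of $i$.

Define $e_j\ge0$ by $R^{e_j}=1+\|X_j-b_j\|_{RT_{\tau_j}}+\|X_{j+1}-b_j\|_{RT_{\tau_j}}$, where the norm has unit ball $RT_{\tau_j}$. The variational formula for relative entropy gives $\mathbb Ee_j\log R\le\beta_j+O(1)$. By (4.2) and the maximal inequality, typically $e_j\le o(1)(k+1-j)$ for all $j\le k$.

We have $T_{\tau_j}\subset CR^{(j-i)_+}T_{\tau_i}$, and typically $k-i$ exceeds any prescribed $o(J)$. Summing the displacements shows that, typically,
$$X_0-b_k\in R^{k+1-i+o(1)}T_{\tau_i},\qquad X_0-X_k\in R^{o(J)}T_{\tau_k},\qquad|t(X_0)-t(X_k)|\le R^{k+o(1)}.\tag{4.4}$$

**Spatial entropy.** For each node choose a parallelepiped $Q_\tau\approx V_\tau$. Take nested grids of translates of $R^mQ_\tau$, for the finitely many integers $m$ used below. Shift them by a common uniform random vector, independently for different nodes. All conditional laws and entropies below are also conditioned on these shifts.

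Write $X_0=(y,t)$ and $z_i=y+tu_{\tau_i}$. Let $\omega=[t_0,t_0+R^{k+1})$, with $t_0\in R^{k+1}\mathbb Z$, be the window containing $t$. For each $k$, put
$$h_i=H\big(\text{the }R^{k+1}Q_{\tau_i}\text{-cell of }z_i\ \big|\ \tau_i,\omega\big)+\mathbb E\log|Q_{\tau_i}|.$$

**Proposition 4.3.** *The average of $h_0-h_k$ over $k$ is at most $o(1)J\log R$.*

**Proposition 4.4.** *The average of $h_0-h_k$ over $k$ is at least $(\eta^2/400-o(1))J\log R$.*

These statements contradict each other. Hence $\eta=0$, which proves Theorem 4.1. It remains to prove the two propositions.

### 4.1 Equidistribution: Proof of Proposition 4.3

Use coordinates in which $Q_{\tau_i}$ is a unit cube, and put
$$z=R^{-k-1}z_i,\qquad s=R^{-k-1}(t-t_0),\qquad v=u_{\tau_J}-u_{\tau_i},\qquad Y=z+sv .$$
Then $s\in[0,1)$ and $v=O(1)$. A bar denotes the cell of side $1/\Lambda$ containing a variable. Let $W$ consist of $\tau_i$, $\omega$ and the cell of side $\Lambda$ containing $z$. Define $W'$ in the same way with $Y$ in place of $z$.

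Call a quantity *tiny* if, for fixed $R$, it can be made arbitrarily small by the choice of $\Lambda,L,J$. For instance, $\mathbb P(W\ne W')\lesssim1/\Lambda$ is tiny.

**Step 1: Slope is nearly independent of position.** Fix $i$ and let $k$ decrease. The variables $W=W_k$ become finer, and $W_{k-m}$ determines $(\bar z,\bar s)$ when $R^m=\Lambda^2$. The variable $\bar v$ does not depend on $k$. By the chain rule,
$$\sum_k I(\bar v;\bar z,\bar s\mid W_k)\le mH(\bar v\mid\tau_i)\lesssim m\log\Lambda.$$
So the average of $I(\bar v;\bar z,\bar s\mid W)$ is tiny.

**Step 2: Time is nearly independent of the line.** Fix $k$, and let $\mathcal D_i=(W',\bar Y,\bar v)$ at level $i$. The variable $\bar s$ does not depend on $i$. The chain rule along each residue class modulo $L$ gives
$$\sum_i I(\bar s;\bar Y,\bar v\mid W',\mathcal D_{i-L},\mathcal D_{i-2L},\dots)\le L\log\Lambda.$$
In the original coordinates, the variables $Y$ at levels $i$ and $l<i$ differ by a function of $(\tau_i,\omega)$. The same is true of $v$.

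On the event (4.3), knowing $W'$ therefore locates both variables at level $l$ to within $O(\Lambda R^{-\eta(i-l)/10})$. It determines all the earlier $\mathcal D_l$ unless a wall of an earlier grid crosses one of these regions. Because of the random shifts, this has probability $O(\Lambda^2R^{-\eta L/10})$, which is tiny.

By Pinsker's inequality, on the event (4.3) the variables $\bar s$ and $(\bar Y,\bar v)$ are independent given $W'$, up to tiny mean error in total variation. We may replace $W'$ by $W$ at tiny additional cost.

**Step 3: Translation invariance.** Let $Z$ be independent and uniform on the unit cube. Given $W$, let $\nu_s$ be the law of $z+Z$ given $\bar s$, and let $\rho_v$ be the law of $Y+Z$ given $\bar v$. Write $U_w$ for translation by $w$. Adding $Z$ turns rounding errors into errors $O(1/\Lambda)$ in total variation.

Consider the law of $Y+Z$ given $(W,\bar s,\bar v)$. By Step 1 it is close to $U_{sv}\nu_s$, and by Step 2 it is close to $\rho_v$. Step 1 also allows us to sample $s$ and $v$ independently.

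Now sample $s,s',v,v'$ independently given $W$. Both $U_{(s-s')v}\nu_s$ and $U_{(s-s')v'}\nu_s$ are close to $\nu_{s'}$. Hence, on the event (4.3),
$$\|U_{(s-s')(v-v')}\nu_s-\nu_s\|_{\mathrm{TV}}\quad\text{has tiny mean.}\tag{4.5}$$

**Step 4: The translations are nondegenerate.** Typically, step $i$ is active with conditional probability at least $1/2$ given $W$. For such $W$, Lemma 4.2(b) shows that $v$ avoids any given slab of width $1/R$ with probability at least $R^{-2}/2$. Here we use that $W$ is a function of $(X_0,\tau_i)$, and that the choice of $\tau_{i+1}$ depends only on $(\tau_i,b_i)$. Therefore, with probability at least $R^{-C}$, independent samples $v_0,\dots,v_n$ span a simplex of volume at least $R^{-C}$.

We also claim that typically $|s-s'|\ge1/R$. Write $s'$ as a function of $W$ and independent randomness. On the event (4.4), $W$ is one of $R^{o(1)}$ values determined by $(\tau_k,b_k)$. If also $|s-s'|<1/R$, then $t(X_k)$ lies in a set of measure $R^{k+o(1)}$ determined by $(\tau_k,b_k)$ and the independent randomness.

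When step $k$ is active, Lemma 4.2(c) gives this set reference probability at most $R^{-\eta/2+o(1)}$. The average of $\alpha_k$ is $o(\log R)$, so the claim follows from (3.1).

Combine these facts with (4.5). Typically there are bounded vectors $w_l=(s-s')(v_l-v_0)$, $1\le l\le n$, with determinant at least $R^{-C}$ in absolute value, each of which changes $\nu_s$ by a tiny amount. Every point of $[0,R^2]^n$ is within $O(1)$ of an integer combination of the $w_l$ with coefficients at most $R^{C'}$. Translation by such a combination still changes $\nu_s$ by a tiny amount.

**Step 5: Entropy.** Given $(\tau_i,\omega)$, let $E$ be the union of those unit cells whose conditional probability, within their cell of side $R^2$, exceeds $R^{-2n}\log R$. The unit neighbourhood of $E$ has density $O(1/\log R)$ in every cube of side $R^2$. Averaging over the translations from Step 4 gives $\mathbb P(z\in E)=o(1)$.

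Let $H_i$ be the entropy of the unit cell of $z$, given $\tau_i$, $\omega$ and its cell of side $R^2$. It follows that $2n\log R-H_i$ has average $o(\log R)$.

Given $(\tau_i,\omega)$, a cell of side $R^2$ at level $i$ is compatible with $O(R^{2n}|Q_{\tau_i}|/|Q_{\tau_{i-1}}|)$ unit cells at level $i-1$, by Lemma 3.1(b). Also $I(\tau_i;X_0\mid\tau_{i-1})\le I_{i-1}$. Hence
$$h_{i-1}-h_i\le(2n\log R-H_i)+I_{i-1}+O(1).$$
Sum over $i\le k$ and use (4.2). ∎

### 4.2 Concentration: Proof of Proposition 4.4

Let $m=\lfloor\eta J/100\rfloor$ and $\tau=\tau_k$, and let $\sigma$ range over the descendants of $\tau$ at level $k+m$. We have $\sum a_\sigma\le D^{J-k-m}S_\tau$. The last term of (4.2) therefore shows that typically
$$a_\tau\ge R^{\eta m/2}\sum_\sigma a_\sigma .$$

In the coordinates $(y+tu_\tau,t)$, divide space into *tiles* $R^kQ_\tau\times[0,R^k)$, grouped into *blocks* $R^{k+m}Q_\tau\times[0,R^k)$. For a block $B$, let $c_B$ be the mean over its tiles of the supremum of $|f_\tau|^2$ on the tile.

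The horizontal spectra of the $f_\sigma$, thickened by a small multiple of the horizontal dual of a block, overlap at most $C^m$ times. This follows by applying Lemma 3.2 at each level. Local constancy and local orthogonality then give
$$\sum_B|B|\,c_B^r\lesssim\Big(C^m\sum_\sigma a_\sigma\Big)^r.$$
Let $E_\tau$ be the union of the tiles on which $\sup|f_\tau|^2>R^{\eta m/4}c_B$. It occupies at most a fraction $R^{-\eta m/4}$ of each block. Typically,
$$\int_{E_\tau^c}|f_\tau|^{2r}\le R^{(r-1)\eta m/4}\sum_B|B|\,c_B^r\le R^{-\eta m/4}a_\tau^r .$$
Since $G_k=o(J\log R)$, inequality (3.1) shows that typically $X_k\in E_\tau$. By (4.4), typically $X_0\in E_\tau+R^{o(J)}T_\tau$.

Given $\tau$, $\omega$ and the cell of $z_0$, the cell of $z_k$ has $O(|Q_{\tau_0}|/|Q_\tau|)$ possible values. Typically $R^mV_\tau\subset V_{\tau_0}$, by (4.3). In that case at most $R^{-\eta m/4+o(J)}|Q_{\tau_0}|/|Q_\tau|$ of these values are compatible with the last inclusion. Hence, on average,
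$$h_k\le h_0-\tfrac14\eta m\log R+o(J\log R).\qquad∎$$

## 5 Decoupling without a bound on the diameter

We prove Theorem 1.3 together with a localized form. For each $P$, tile $\mathbb R^d$ by translates $T$ of a parallelepiped comparable to $T_P$. Then every $N$-bounded family and every measurable $\Omega$ with $|\Omega|\le1$ satisfy
$$\int_\Omega\Big|\sum_Pf_P\Big|^2\lesssim_\varepsilon N^\varepsilon\sum_P\sum_T|\Omega\cap N^\varepsilon T|^{1/r'}\|f_P\|_{L^{2r}(T)}^2+N^{-1/\varepsilon}\sum_P\|f_P\|^2.\tag{5.1}$$

Call a finite set $F\subset\mathbb R^d$ *$\delta$-convex* if there are unit vectors $\nu_a$ with
$$\nu_a\cdot(a'-a)\ge\delta|a'-a|\qquad(a,a'\in F).$$
Norms of trigonometric polynomials are taken with respect to the mean value on $\mathbb R^d$.

**Proposition 5.1.** *If $|F|\le N$ and $F$ is $N^{-C}$-convex, then*
$$\Big\|\sum_{a\in F}c_ae^{2\pi ia\cdot x}\Big\|^2\lesssim_{C,\varepsilon}N^\varepsilon\sum|c_a|^2.$$

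We also need two elementary lemmas.

**Lemma 5.2.** *Suppose this inequality holds with constant $\Gamma$ for all $\delta/2$-convex sets of size $|F|$. Let $F$ be $\delta$-convex and $C_d\rho/\delta$-separated, and let $f_a$ have spectrum in $B(a,\rho)$. Then*
$$\Big\|\sum f_a\Big\|^2\lesssim\Gamma\Big\|\sum|f_a|^2\Big\|_r\le\Gamma\sum\|f_a\|^2.$$
*This holds both for integrals and for mean values.*

*Proof.* Round $F$ to $\rho\mathbb Z^d$; it remains $\delta/2$-convex. Write $f_a=e^{2\pi ia\cdot x}g_a$. On each period cube, apply the Sobolev inequality in $x'$ to $\sum e^{2\pi ia\cdot x}g_a(x')$, and then the hypothesis in $x$. Summing over cubes bounds the left side by
$$C\,\Gamma\sum_{|\alpha|\le d}\Big\|\sum_a|\rho^{-|\alpha|}\partial^\alpha g_a|^2\Big\|_r.$$
Bernstein's inequality for $\ell^2$-valued functions finishes the proof. ∎

**Lemma 5.3.** *Let $|F|\le N$, $\rho_0>0$ and $\Lambda\ge10$. Then $F$ splits into $O_\varepsilon(N^\varepsilon)$ parts of the following form. For some $\rho\in[\rho_0,\Lambda^{1/\varepsilon}\rho_0]$, the part is a union of clusters of radius $2\rho$, whose centres lie in $F$ and are $\Lambda\rho/2$-separated.*

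*Proof.* Put $n_a(\rho)=|F\cap\overline B(a,\rho)|$. Each $a$ has a radius $\rho=\Lambda^k\rho_0$, with $0\le k\le1/\varepsilon$, such that $n_a(\Lambda\rho)\le N^\varepsilon n_a(\rho)$. Sort the points by $k$, and take a maximal $2\rho$-separated set of centres in each class.

In any set of centres, the one minimizing $n_a(\rho)$ has at most $N^\varepsilon$ centres within distance $\Lambda\rho/2$. So the centres can be coloured with $O(N^\varepsilon)$ colours as required. ∎

*Proof of Theorem 1.3 and (5.1).* Dominance gives $\|Q-P\|_{\mathcal M_P}\lesssim\ell_P(Q)+1$ for $Q\in\mathcal K$. Hence any $CN$-separated subset of $\Theta$ is $cN^{-2}$-convex, with normals $\nabla\ell_P/|\nabla\ell_P|$. By Lemma 3.2, Proposition 5.1 and the last two lemmas, we can decouple into clusters of diameter $N^{O_\varepsilon(1)}$.

Replace $\mathcal K$ by the larger set $\mathcal K'=\bigcap_P\{\ell_P\ge0\}$, truncated by a very wide vertical cylinder. Distances do not increase. By dominance, distances within $\Theta$ decrease by only $O(1)$, and heights remain comparable. The lower boundary of $\mathcal K'$ is $O(N^2)$-Lipschitz, so each cluster is a family of depth $N^{O_\varepsilon(1)}$. Theorem 4.1 now gives Theorem 1.3.

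For (5.1), decouple each cluster along a tree as in Section 4, with ratio $N^{\varepsilon/2}$ and $O_\varepsilon(1)$ levels. Fix $\varepsilon'$ much smaller than the reciprocal of the number of levels times $\varepsilon$. Each step, including the initial step to clusters, has constant $O(N^{\varepsilon'})$.

After multiplication by a band-limited bump, each step holds locally on translates $B$ of a box contained in $CN^{\varepsilon/2}T_P$ for all leaves $P$ below it. For a weight $w\ge0$ and a node $\tau$, Hölder's inequality gives, up to rapidly decaying tails,
$$\int w|f_\tau|^2\lesssim N^{\varepsilon'}\sum_\sigma\sum_B\|w\|_{L^{r'}(B)}\|f_\sigma\|^2_{L^{2r}(N^{\varepsilon'}B)}=N^{\varepsilon'}\sum_\sigma\int w_\sigma|f_\sigma|^2.$$
Here $w_\sigma=\sum_Bw_{\sigma,B}$ is chosen by duality, with $w_{\sigma,B}$ supported in $N^{\varepsilon'}B$ and $\|w_{\sigma,B}\|_{r'}=\|w\|_{L^{r'}(B)}$.

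Start with $w=1_\Omega$ and iterate. The final weights satisfy $\int_Tw_P^{r'}\lesssim N^{\varepsilon}|\Omega\cap N^\varepsilon T|$. One more application of Hölder's inequality gives (5.1), after renaming $\varepsilon$. ∎

### 5.1 Exponential sums: Proof of Proposition 5.1

We induct on $d$, keeping $r$ fixed. For $d=1$, the set $F$ has at most two points. For $d\ge2$, let $\gamma\le1$ be the infimum of the exponents that can replace $\varepsilon$ for every $C$, and suppose $\gamma>0$. Write $\lessapprox$ for inequalities up to a factor $O_{C,\varepsilon}(N^\varepsilon)$, for every $\varepsilon>0$.

Let $|c_a|\le1$, and let $f_E$ denote the sum over $E\subset F$. Then $\|f_E\|^2\lessapprox|E|^{1+\gamma}$. We will prove
$$\|f_F\|^2\lessapprox N^{1+\gamma-c}\tag{5.2}$$
with $c>0$ independent of $C$. By dyadic decomposition of the coefficients, this contradicts the definition of $\gamma$.

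We may assume that all $\nu_a$ lie within angle $1/10$ of $\mathbf e$. Put $\delta=N^{-C}$ and $M=N^{\gamma/16}$. We may also assume $|F|\ge N/M$. Give each $a$ the interval $[\rho_a^-,\rho_a^+]$ whose endpoints are the least radii with $n_a(\rho)\ge N^{1/2}$ and $n_a(\rho)\ge N/M$, respectively.

**Claim 5.4.** *If the intervals of the points of $E$ have a common point $\rho_0$, then $f_E$ satisfies the bound (5.2).*

*Proof.* Apply Lemma 5.3 with $\Lambda=N\delta^{-2}$, first above $\rho_0$ and then below $\rho_0/\Lambda$, and pigeonhole. We may assume that $E$ consists of $k$ large clusters of about $m$ points each, and that these consist of small clusters of at most $N/M$ points. The balls of radius $\rho_0$ about the large centres are disjoint, so $k\le N^{1/2}$.

*Case 1: $k\le M^{1/2}$.* Inside a large cluster, rescale so that the centres of the small clusters are $1$-separated and have diameter $N^{O(1)}$. The half-spaces $\nu_a\cdot(\cdot-a)\ge0$, with a wide vertical cylinder, cut out an epigraph with $1$-Lipschitz lower boundary. In it, the points $a+c\delta\mathbf e$ and the modulated small clusters form a family of depth $N^{O(1)}$. Lemma 5.2 and Theorem 4.1 give
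$$\|f_E\|^2\lessapprox k^\gamma N(N/M)^\gamma\le N^{1+\gamma}M^{-\gamma/2}.$$

*Case 2: $k>M^{1/2}$.* For each large centre $a$, consider the convex cone
$$\mathcal C_a=\{\nu\ne0:\ \nu\cdot(a'-a)\ge\tfrac\delta2|\nu||a'-a|\text{ for all large centres }a'\}.$$
Its interior contains $\nu_b$ for $b=a$ and for every $b$ in the cluster.

If several of these cones meet a hyperplane $\zeta^\perp$, then their centres project along $\zeta$ to a $\delta/2$-convex set. By induction and Lemma 5.2, these clusters decouple with constant $\lessapprox1$. Greedily remove such collections of at least $k^{1-\gamma/2}$ clusters. Together they contribute $\lessapprox k^{\gamma/2}km^{1+\gamma}$, which is acceptable. Afterwards, every hyperplane through the origin meets fewer than $k^{1-\gamma/2}$ cones.

We use Matoušek's partition theorem [Ma]: given at most $k$ points of $\mathbb R^n$ in general position and $2\le t\le k/(2n+2)$, they can be split into $O(t)$ classes of size $O(k/t)$, each contained in a simplex, so that every hyperplane crosses $O(t^{1-1/n})$ simplices. For $n=1$, use intervals.

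Apply this with $t=k^{\gamma/4}$ to the slightly perturbed directions $\nu_a$, in an affine chart. Discard each cluster whose cone meets a facet hyperplane of its simplex. This discards $O(k^{1-\gamma/4})$ clusters, whose contribution $\lessapprox(k^{1-\gamma/4}m)^{1+\gamma}$ is acceptable. Each remaining cone lies over its simplex $\Delta$.

Let $F_\Delta$ be the sum of $|f_{\text{cluster}}|^2$ over the clusters assigned to $\Delta$. A nonzero frequency $\zeta=b'-b$ of $F_\Delta$ satisfies $\nu_b\cdot\zeta>0>\nu_{b'}\cdot\zeta$, so $\zeta^\perp$ crosses $\Delta$.

Let $\Pi_\Delta$ be the projection onto all frequencies with this crossing property. It is built from boundedly many half-space projections, so by M. Riesz's theorem it is uniformly bounded on $L^p$ for $1<p<\infty$. The map $(G_\Delta)\mapsto\sum\Pi_\Delta G_\Delta$ thus has norm $O(t^{1-1/p})$ from $\ell^pL^p$ to $L^p$. For $p=2$, the crossing bound improves this by $t^{-1/(2n)}$.

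Interpolating, and treating the zero frequency separately, we get
$$\Big\|\sum_\Delta F_\Delta\Big\|_r\lessapprox km+t^{-c}km^{1+\gamma}.$$
Lemma 5.2 costs a further factor $k^\gamma$. Since $km\lesssim N$ and $M^{1/2}<k\le N^{1/2}$, the claim follows. ∎

To finish, let $L=N^{c'}$ with $c'$ small. Choose $O(L)$ cut points so that each complementary open interval contains at most $N/L$ of the $\rho_a^-$. The points whose intervals contain a cut are handled by Claim 5.4 and the triangle inequality.

The other points form $O(L)$ ordered blocks $E_l$, each of size at most $N/L$. Let $l<l'$, and let $\rho$ be a cut between these blocks. Then $E_l$ is covered by $M$ balls of radius $2\rho$, while each cube of diameter $\rho$ contains fewer than $N^{1/2}$ points of $E_{l'}$.

On spatial cubes of side $1/\rho$, apply local constancy to the $M$ pieces of $f_{E_l}$ and local orthogonality to $f_{E_{l'}}$. Since $r\le3$, Hölder's inequality gives
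$$\operatorname{mean}\big(|f_{E_l}|^{2r-2}|f_{E_{l'}}|^2\big)\lessapprox\big(M^2N^{1+\gamma}\big)^{r-1}N^{1+\gamma/2}\le N^{(1+\gamma)r-\gamma/4}.$$
Pointwise, $|\sum_lf_{E_l}|$ is at most the largest term plus $O(L)$ times the second largest. Therefore
$$\Big\|\sum_lf_{E_l}\Big\|^{2r}\lessapprox L(N/L)^{(1+\gamma)r}+L^{2r+2}N^{(1+\gamma)r-\gamma/4}.$$
For small $c'$, this proves (5.2). ∎

## 6 Application to affine restriction

From now on $n\ge2$ and $r=r_n$, so $r'=(n+2)/2$. Split the hypersurface into boundedly many parts according to the normal direction. Each part lies on the graph of a finite convex function, namely the supremum of its supporting affine functions. So it suffices to treat a graph $\Phi(\xi)=(\xi,\varphi(\xi))$ with $\varphi:\mathbb R^n\to\mathbb R$ convex. To apply Section 3, we truncate its epigraph by a sufficiently wide vertical cylinder.

We identify subsets of $\mathbb R^n$ with subsets of the graph, and write
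$$\kappa=\det\nabla^2\varphi,\qquad d\mu=\kappa^{1/(n+2)}d\xi,\qquad Eg(x)=\int e^{2\pi ix\cdot\Phi}g\,d\mu .$$
The measure $\mu$ is invariant under volume-preserving affine maps. We use two standard consequences of the area formula and Hölder's inequality:
$$\int_{\{\nabla\varphi\in V\}}\kappa\le|V|,\qquad\mu(A)\le\sigma(A)^{\frac{n+1}{n+2}}\,|\text{normals of }A|^{\frac1{n+2}}.\tag{6.1}$$

A *unit ellipsoid* is one with the volume of the unit ball. It can be mapped to that ball by a volume-preserving affine map that preserves the upward direction. Hence (6.1) gives $\mu(B)\lesssim1$ for every unit ellipsoid $B$.

**Proposition 6.1.** *There is $c=c(d)>0$ with the following property. Suppose $g$ is supported in a union of $M$ unit ellipsoids, and $\int_B|g|^2d\mu\le1/M$ for every unit ellipsoid $B$. Then $\int_\Omega|Eg|^2\lesssim M^{-c}$ whenever $|\Omega|\le1$.*

*Proof of Theorem 1.1.* Let $|\Omega|=1$ and $|g|\le1_A$, with $\mu(A)=N\ge1$. Exhaust $A$, up to a null set, by successively removing a unit ellipsoid that captures at least half the largest possible remaining measure.

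For dyadic $M$, let $g_M$ be the part of $g$ removed in steps $M,\dots,2M-1$. Every unit ellipsoid carries $O(\min(1,N/M))$ of its squared norm. By Proposition 6.1,
$$\int_\Omega|Eg|\lesssim\sum_M\big(\min(M,N)M^{-c}\big)^{1/2}\lesssim N^{(1-c)/2}.$$
The same bound is trivial for $N<1$.

Put $s_0=2/(1+c)$. By dilation, $E$ has restricted weak type $(s_0',rs_0)$ with a constant depending only on $d$. Decrease $c$ so that $s_0'\le rs_0$. Marcinkiewicz interpolation with the $L^1\to L^\infty$ bound gives $E:L^{s'}(\mu)\to L^{rs}$ for all $s>s_0$. Since $s_0<2$, duality proves the theorem. ∎

Proposition 6.1 rests on two lemmas. Call $A\subset\mathbb R^n$ *$N$-regular* if $|A|\le N$ and, at every $\xi\in A$, the function $\varphi$ is twice differentiable, $|\nabla\varphi(\xi)|\le N$, and
$$N^{-1}|z|^2\le\varphi(\xi+z)-\varphi(\xi)-\nabla\varphi(\xi)\cdot z\le N|z|^2\qquad(|z|\le1/N).$$
We take $M$ large, and $\lessapprox$ now hides factors $O_\varepsilon(M^{O(\varepsilon)})$.

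**Lemma 6.2.** *Let $g$ be supported in the unit ball, with $\|g\|_{L^2(\mu)}\le1$. After removing a set of $\mu$-measure at most $M^{-10}$, the function $g$ lives on an $M^C$-regular set, and $\{|Eg|\ge M^{-3}\}$ is covered by $M^C$ unit balls. Here $C=C(d)$.*

**Lemma 6.3.** *Let $g$ live on a bounded $M^C$-regular set, with $m=\|g\|_{L^2(\mu)}^2\le1$ and $\int_B|g|^2d\mu\le1/M$ for all unit ellipsoids $B$. Let $|\Omega|\le1$, and suppose $\Omega$ is covered by $M^C$ unit balls. Then, for some $c=c(d,C)>0$,*
$$\int_\Omega|Eg|^2\lessapprox m|\Omega|^{\frac1{n+2}}+M^{-5}\qquad\text{and}\qquad\int_\Omega|Eg|^2\lesssim M^{-c}.$$

*Proof of Proposition 6.1.* Write $g=\sum g_i$, with disjoint supports in unit ellipsoids $B_i$. Note that $|Eg|^2\lesssim M$. Apply Lemma 6.2 in the coordinates of each $B_i$; the removed sets change $Eg$ by $O(M^{-4})$. The set $U_i=\{|Eg_i|\ge M^{-3}\}$ is then covered by $M^C$ translates of the ellipsoid dual to $B_i$.

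Regard the shapes of the $B_i$ as points of $SL_d(\mathbb R)/SO(d)$. If two shapes are at distance more than $C_1\log M$, with $C_1$ large, then $|U_i\cap U_j|\le M^{-5}$. Remove all these intersections from $\Omega$, at cost $O(M^{-2})$.

This symmetric space has finite Nagata dimension [LS]. That is, for every $\rho>0$ it has a partition into sets of diameter $O(\rho)$ such that every set of diameter at most $\rho$ meets $O(1)$ parts. Take $\rho=C_1\log M$, and group the $g_i$ accordingly into functions $g^k$, with squared norms $m_k$.

Let $\Omega_k$ be the part of $\Omega$ covered by the $U_i$ of class $k$. These sets have bounded overlap, so
$$\int_\Omega|Eg|^2\lesssim\sum_k\int_{\Omega_k}|Eg^k|^2+M^{-2}.$$
In the coordinates of any one ellipsoid of class $k$, the pair $(g^k,\Omega_k)$ satisfies the hypotheses of Lemma 6.3, with an exponent depending only on $d$.

Use the first bound of that lemma when $|\Omega_k|\le M^{-c/2}$, together with $\sum m_k\le1$. Use the second for the $O(M^{c/2})$ other classes. Both sums gain a power of $M$. ∎

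### 6.1 Regularity and sparse level sets: Proof of Lemma 6.2

**Regularity.** By (6.1), the set where $|\nabla\varphi|>\Lambda$ has $\mu$-measure $O(\Lambda^{-1/(n+2)})$. Remove it, with $\Lambda$ a large power of $M$.

For a convex function $\phi$, averaging over spheres gives
$$\phi(\xi+z)-\phi(\xi)-\nabla\phi(\xi)\cdot z\lesssim|z|^2\sup_{\rho\le2}\rho^{-n}\Delta\phi(B(\xi,\rho))\qquad(|z|\le1).$$
Apply this to the largest $2\Lambda$-Lipschitz convex minorant $\phi$ of $\varphi$. By the maximal inequality, the right side is $O(N|z|^2)$ outside a set of Lebesgue measure $O(\Lambda/N)$. At the remaining points, the slopes of $\phi$ stay below $2\Lambda$ on $B(\xi,c/N)$, so $\phi=\varphi$ there. This gives the upper bound in the definition of regularity.

Next, apply the same inequality to the Legendre transform of $\varphi|_{B(0,2)}$, which is $2$-Lipschitz. It has a quadratic upper bound $O(N|w|^2)$ at all slopes in $B(0,\Lambda)$ outside a set of measure $O(\Lambda^n/N)$. Legendre duality gives the lower bound for $\varphi$.

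By (6.1) and Hölder's inequality, the exceptional sets have total $\mu$-measure below $M^{-10}$ when $N$ is a large power of $M$.

**Cells.** For a bounded $N$-regular set $A$ and $L\ge1$, choose a maximal $1$-separated set of points $P$ in $\Phi(A)+L^{-1}\mathbf e$, and partition $A$ into corresponding cells $A_P$. Regularity and Lemma 3.1 show that these points are $(NL)^{O(1)}$-bounded.

If $L$ is at least a large power of $N$, then $\theta_P$ lies between the balls of radii $N^{-1}L^{-1/2}$ and $NL^{-1/2}$. In that case $\nabla\varphi$ varies by $O(NL^{-1/2})$ on the support of the bump $\chi_P$ from Lemma 3.2.

**Claim 6.4.** *Let $L$ be at least a large power of $N$, and let $x_1,\dots,x_k\in\mathbb R^d$. After removing from $A$ a set of measure $O(k^2N^CL^{-1/10})$, every remaining cell satisfies*
$$\Big|\int e^{2\pi ix\cdot\Phi}\chi_P^2\,d\xi\Big|\lesssim L^{-1/4}|\theta_P|$$
*whenever $|x_j-x_l|\ge L$ and $x\in x_j-x_l+L^{1/10}T_P$.*

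*Proof.* For each such difference $(y,t)=x_j-x_l$, remove the $\xi$ with $|y+t\nabla\varphi(\xi)|<L^{-1/10}|(y,t)|$. Their slopes lie in a ball of radius $O(NL^{-1/10})$, so (6.1) bounds their measure.

On the support of each remaining $\chi_P$, the phase $x\cdot\Phi$ has derivative $\gtrsim L^{9/10}$ in a fixed direction. By convexity, this derivative is monotone along lines in that direction. Van der Corput's lemma bounds the integral by
$$CL^{-9/10}\|\nabla\chi_P^2\|_1\lesssim NL^{-2/5}|\theta_P|.\qquad∎$$

**The level set.** Suppose $|Eg|\ge M^{-3}$ at $k$ points that are $L$-separated, where $L$ is a large power of $kN$. Apply Claim 6.4; the removal changes $Eg$ by less than $M^{-3}/2$.

Write $a=g\kappa^{1/(n+2)}$, and let $g_P,a_P$ be the restrictions to $A_P$. The Gram matrix of the functions $e^{2\pi ix_j\cdot\Phi}\chi_P$ has norm $O(|\theta_P|)$, so
$$\sum_j|Eg_P(x_j)|^2\lesssim|\theta_P|\,\|a_P\|_2^2.$$
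Since $\sum_P|\theta_P|\lesssim1$, Cauchy–Schwarz gives $kM^{-6}\lesssim\|a\|_2^2\le N^C$. This fails when $k$ is a large fixed power of $M$. Hence the level set is covered by $k$ balls of radius $L$, and so by $M^C$ unit balls. ∎

### 6.2 Shrinking the time interval: Proof of Lemma 6.3

Split into $O(\log M)$ dyadic ranges of $\kappa$. A volume-preserving scaling of polynomial size reduces to $\kappa\approx1$.

Let $L_0=M^{C_0}$, with $C_0=C_0(d,C)$ large. Apply Claim 6.4 with $L=L_0$ to the centres of the balls covering $\Omega$. The removal changes $Eg$ by $O(M^{-10})$. A *window* of length $L$ is a set $\mathbb R^n\times[t_0,t_0+L)$.

**A basic estimate.** Let $\Omega'\subset\Omega$ and $1\le L\le L_0$. Assume that either $L=L_0$, or $\Omega'$ lies in a window of length $L$. Form the cells at height $1/L$, and put
$$m_P=\|g_P\|_{L^2(\mu)}^2,\qquad W_P=L^{n/2}|\theta_P|,\qquad\beta_P=\max_T|\Omega'\cap M^\varepsilon T|.$$
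We claim that every set $\mathcal P$ of cells satisfies
$$\int_{\Omega'}\Big|\sum_{P\in\mathcal P}Eg_P\Big|^2\lessapprox\sum_{P\in\mathcal P}m_P\min(\beta_PW_P,W_P^{-1})^{1/r'}+M^{-5}.\tag{6.2}$$

Let $f_P=\psi(t)e^{2\pi it/L}Eg_P$. Here $\psi$ is a sum of nonnegative band-limited bumps of width about $L$, chosen so that $\psi\lesssim1$ everywhere and $\psi\ge1$ on the windows meeting $\Omega'$. The $f_P$ form an $M^{O(1)}$-bounded family. Put $s_T=\sup_T|f_P|^2$.

By (6.1) and Lemma 3.1(c), $|A_P|\lesssim|V_P|\approx L^{-n}/|\theta_P|$. Cauchy–Schwarz therefore gives
$$s_T\lesssim L^{-n/2}W_P^{-1}m_P .$$
Summing over the tiles for which $M^\varepsilon T$ meets $\Omega'$, we also have
$$\sum_Ts_T\lessapprox|\theta_P|m_P=L^{-n/2}W_Pm_P .$$
For tiles in one window, this is Plancherel's theorem with local constancy. When $L=L_0$, sort the windows into $M^{2\varepsilon}$ residue classes. Within a class, the Gram matrix entries between different windows are $O(L^{-1/4}|\theta_P|)$ by Claim 6.4. There are fewer than $L^{1/4}$ relevant tiles, so these entries are harmless.

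Now $|T|^{1/r}\approx L^{n/2}W_P^{-1/r}$, and the term of $P$ in (5.1) is at most
$$|T|^{1/r}\sum_T|\Omega'\cap M^\varepsilon T|^{1/r'}s_T.$$
Bounding each intersection by $\beta_P$ gives $\lessapprox m_P(\beta_PW_P)^{1/r'}$. Hölder's inequality instead gives $\lessapprox|T|^{1/r}(\sum s_T^r)^{1/r}\lessapprox m_PW_P^{-1/r'}$. This proves (6.2).

The minimum in (6.2) is at most $\beta_P^{1/2}$. Taking $L=L_0$ proves the first bound of the lemma.

**The power gain.** Let $c>0$ be small, let $\varepsilon\ll c$, and put $\Omega_0=\Omega\cap\{|Eg|^2\ge M^{-c}\}$. It suffices to rule out $\int_{\Omega_0}|Eg|^2\ge M^{-c}$. If this holds, then (6.2) gives a cell with $\beta_P\ge M^{-O(c)}$. So some window of length $L_0$ contains measure at least $M^{-O(c)}$ of $\Omega_0$.

**Claim 6.5.** *There are $c_1>c_0>0$ and $b_0>0$, depending only on $d$, with the following property. Let $c\le b\le b_0$. Suppose $\Omega'\subset\Omega_0$ lies in a window of length $L\in[1,L_0]$, and $|\Omega'|\ge M^{-b}$. Then $L>M^{c_1}$, and some window of length $LM^{-c_0}$ contains measure at least $M^{-O(b)}$ of $\Omega'$.*

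If $c$ is small enough, we can apply the claim more than $C_0/c_0$ times. The length then falls below $M^{c_1}$, which is a contradiction. So the claim completes the proof.

*Proof of Claim 6.5.* Put $\beta=M^{-3r'b}$, and call $P$ *heavy* if $\min(\beta_PW_P,W_P^{-1})\ge\beta$. We have $\int_{\Omega'}|Eg|^2\ge M^{-2b}$, while the other cells contribute $\lessapprox M^{-3b}$ by (6.2). Hence
$$\int_{\Omega'}\Big|\sum_{P\text{ heavy}}Eg_P\Big|^2\gtrsim M^{-2b}.\tag{6.3}$$
A heavy cell has $\beta\le W_P\le1/\beta$. It also has a dilated tile $\widetilde T_P$ with $|\Omega'\cap\widetilde T_P|\ge\beta^2$.

*Suppose that $L\le M^{c_1}$.* Then $\beta\lesssim|\widetilde T_P|\le M^{O(c_1+b)}$. By Cauchy–Schwarz, some $\widetilde T_P$ meets a fraction $\gtrsim\beta^4$ of the heavy tiles, each in measure $\gtrsim\beta^4$.

The shapes of these tiles are comparable within a factor $M^{O(c_1+b)}$. By Lemma 3.2, after a linear change of coordinates, there are thus at most $M^{O(c_1+b)}$ heavy cells. Each is covered by $O(1/\beta)$ unit ellipsoids, so $m_P\lesssim1/(\beta M)$.

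Plancherel's theorem now bounds the left side of (6.3) by $M^{O(c_1+b)-1}$. This is impossible for small $c_1$ and $b_0$.

*Now let $L>M^{c_1}$*, and put $c_0=c_1/(2n+2)$. Suppose that every window of length $LM^{-c_0}$ contains measure less than $\beta^2/4$ of $\Omega'$. For each heavy $P$, the pairs of points of $\Omega'\cap\widetilde T_P$ whose times differ by at least $LM^{-c_0}$ then have measure at least $\beta^4/2$.

By greedy selection, the heavy cells split into $O(\beta^{-4}\log M)$ groups, such that the tiles in each group share one such pair. By Lemma 3.1(c), each group has a vector $v$ with
$$u_P-v\in CM^{c_0+\varepsilon}V_P$$
for all its members.

Apply Lemma 3.3, and then Theorem 1.3 in dimension $d-1$ at the larger exponent $q=2(n+1)/(n-1)$. Since $|\Omega'|\le1$, a group contributes
$$\lessapprox M^{c_0}\sum_P\|f_P\|_q^2\lesssim M^{c_0}\sum_P(Lm_P)^{2/q}(|\theta_P|m_P)^{1-2/q}\le M^{c_0}\beta^{-1}L^{-\frac1{n+1}}\le\beta^{-1}M^{-c_0}.$$
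The left side of (6.3) is therefore $\lessapprox\beta^{-9}M^{-c_0}$. This is impossible for small $b_0$. ∎
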